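\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\II}{\mathit{II}}

\begin{document}
\title[Minimal Surfaces in the Sphere]{Weighted Distance and the Isoperimetric Inequality for Minimal Surfaces in the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp isoperimetric inequality $4\pi A\leq L^{2}+A^{2}$ is proved for every compact minimal surface in $\Sp^{3}$ or $\Sp^{4}$, with no restriction on its topology or position. This settles the spherical isoperimetric problem of Choe and Gulliver in codimension at most two. The corresponding inequality, with a mean curvature term, is obtained for $n$-dimensional submanifolds of $\Sp^{n+2}$ for all volumes when $n\leq4$, and up to the volume of a geodesic ball of radius $\pi/4$ for every $n$. Equality is attained only by geodesic balls of great spheres. The proof uses the closest points of a weighted distance function whose weight solves a Neumann problem.
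\end{abstract}
\maketitle

\section{Introduction}

A domain of area $A$ and boundary length $L$ in the simply connected surface of constant curvature $\kappa$ satisfies $4\pi A\leq L^{2}+\kappa A^{2}$. The isoperimetric problem for minimal surfaces asks whether the same is true for every compact minimal surface in a simply connected space form of curvature $\kappa$. For $\kappa=0$, discs were treated in [Car] T. Carleman, and surfaces with weakly connected boundary in [LSY] P. Li, R. Schoen and S.-T. Yau. The hypotheses on the topology were removed in [Br] S. Brendle for codimension $m\leq2$, and codimensions three and four were added in [HX] B.-X. Han and Z.-F. Xu.

\medskip
\textbf{EUCLIDEAN ISOPERIMETRIC INEQUALITY} \emph{[Br], [HX]}

\emph{If $\Sigma^{n}$ is a compact minimal submanifold of $\R^{n+m}$ with $m\leq4$, and $\omega_{n}$ is the volume of the unit $n$-ball, then}
\[
|\partial\Sigma|\geq n\,\omega_{n}^{1/n}\,|\Sigma|^{(n-1)/n}.
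\]

The problem for $\kappa\neq0$ goes back to J. Choe and R. Gulliver; see also the survey [Cho]. In hyperbolic space they proved the sharp inequality for surfaces with radially connected boundary [CG1]. For minimal surfaces in a hemisphere they obtained $2\pi A\leq L^{2}+A^{2}$, which has half of the expected constant, and under further hypotheses a sharp inequality for a modified area [CG2]. For minimal discs the sharp inequality follows from the Gauss equation and Bol's inequality [Bo]. One can also regard $\Sp^{4}$ as a hypersurface of $\R^{5}$ and apply the form of [HX] which includes the mean curvature. This gives $L+2A\geq2\sqrt{\pi A}$, which is empty for $A\geq\pi$. A logarithmic Sobolev inequality on minimal submanifolds of spheres is proved in [P] D. Pham, and a sharp $L^{2}$ Sobolev inequality on submanifolds in [CM] J. S. Case and D. Mengesha. To our knowledge, the sharp isoperimetric inequality has remained open even for minimal surfaces in a hemisphere of $\Sp^{3}$.

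In this article we prove it in all of $\Sp^{4}$. The idea comes from [D] O. C. Durumeric, where the nonuniform thickness of a curve is measured by the weighted distance functions $\Vert p-x\Vert^{2}\mu(x)^{-2}$. The points $p$ for which a given $x$ is critical form a round sphere or a plane, and these are the fibers of a generalized normal exponential map $\exp^{\mu}$. Along a circular arc of curvature $1$ with $\mu(s)=\cos\frac{s}{2}$, all the fibers pass through one point. This is the Horizontal Collapsing Property of [D, Theorem 2]. The weight $\cos\frac{r}{2}$ on a geodesic ball of $\Sp^{n}$ behaves in the same way, and it is our model. On an arbitrary submanifold $\Sigma$ we choose $\mu$ so that the trace of the collapsing condition holds. We then count the points $p$ near the center of the sphere according to their $\mu$-closest points on $\Sigma$.

\begin{definition}
For $n\geq2$ and $0\leq R\leq\pi$, let $B_{R}$ be a closed geodesic ball of radius $R$ in the unit sphere $\Sp^{n}$, and let $V(R)=|B_{R}|$. The isoperimetric function $I:[0,|\Sp^{n}|]\rightarrow\R$ is defined by $I(V(R))=|\partial B_{R}|=V^{\prime}(R)$.
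\end{definition}

Throughout, $\Sigma$ is a compact $n$-manifold, possibly with boundary, which is smoothly immersed in $\Sp^{n+2}$, and $H$ is the trace of its second fundamental form in $\Sp^{n+2}$. Hypersurfaces are included through $\Sp^{n+1}\subset\Sp^{n+2}$.

\begin{theorem}
Let $n=2$, $3$ or $4$, and $0<|\Sigma|<|\Sp^{n}|$. Then,
\begin{equation}
|\partial\Sigma|+\int_{\Sigma}|H|\geq I(|\Sigma|). \label{main}
\end{equation}
Equality holds if and only if $\Sigma$ is a geodesic ball of a great $n$-sphere.
\end{theorem}

For $n=2$ one has $I(A)^{2}=A(4\pi-A)$, and the inequality below is trivial when $A\geq4\pi$. Hence we obtain the following.

\begin{corollary}
Every compact immersed minimal surface in $\Sp^{3}$ or $\Sp^{4}$ with area $A$ and boundary length $L>0$ satisfies
\[
4\pi A\leq L^{2}+A^{2},
\]
with equality only for geodesic discs of great $2$-spheres.
\end{corollary}

A second choice of the weight works in every dimension, up to a radius which does not depend on $n$.

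\begin{theorem}
Let $n\geq2$ be arbitrary and $0<|\Sigma|\leq V(\pi/4)$. Then (\ref{main}) holds, with the same case of equality.
\end{theorem}

\begin{theorem}
Let $\Sigma$ be connected and minimal with $\partial\Sigma\neq\varnothing$, and let $\lambda_{1}$ denote the first Dirichlet eigenvalue.

i. If $|\Sigma|=V(R)$, where either $n\leq4$ and $R<\pi$, or $R\leq\pi/4$, then $\lambda_{1}(\Sigma)\geq\lambda_{1}(B_{R})$.

ii. For every $n\geq2$, if $\lambda_{1}(\Sigma)\leq n$, then $|\Sigma|\geq\frac{1}{2}|\Sp^{n}|$. The hemisphere shows that this is sharp.
\end{theorem}

We do not settle the problem in codimension three or more, nor for $n\geq5$ and $|\Sigma|>V(\pi/4)$. Remark 2 shows where the proof stops.

Besides [D], the argument draws on the following sources. Solving a Neumann problem and bounding a Jacobian by a trace is the Alexandrov--Bakelman--Pucci method, as used by X. Cabr\'{e} [Cab] for domains and in [Br] for submanifolds. The idea of going past codimension two by a sharp radial estimate on the global contact fibers appears in [HX], where the fibers have dimension four. Our Lemma \ref{convex} is a weighted three-dimensional estimate of this kind, with a different proof. It is needed because the measure with which we count is not positive. The kernel $1-a\cdot x$ used below also occurs in the refractor problem [GH].

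Section 2 fixes the notation. In Section 3 we compute the fibers and the Jacobian of the exponential map. Section 4 contains the estimate on convex sets and the resulting volume inequality. The model weights and the counting measures are worked out as examples in Section 5. The weight on $\Sigma$ is constructed in Section 6, which ends with the proofs of the theorems.

\section{Notation and Definitions}

\begin{notation}
We regard $\Sp^{n+2}$ as the unit sphere of $\R^{n+3}$, and write $x$ both for a point of $\Sigma$ and for its position vector. The induced metric is $g$, and $\nabla$, $\nabla^{2}$, $\Delta$ refer to $g$. The outward unit conormal of $\partial\Sigma$ is $\nu$. The two-dimensional normal space of $\Sigma$ in $\Sp^{n+2}$ is $N_{x}$, and $\II$ is the second fundamental form with values in $N_{x}$. The component of $a\in\R^{n+3}$ tangent to $\Sigma$ is $a^{T}$.
\end{notation}

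\begin{definition}
A weight is a function $\mu=e^{-u/2}$ with $u\in C^{2}(\Sigma)$. For $a\in\R^{n+3}$ we define
\[
F_{a}(x)=(1-a\cdot x)\,\mu(x)^{-2},\qquad G(a)=\min_{x\in\Sigma}F_{a}(x).
\]
We also put $\xi=\nabla u$ and $q=(1+|\xi|^{2})^{-1/2}$.
\end{definition}

\begin{remark}
If $|x|=1$ and $a=2p/(1+|p|^{2})$, then $|p-x|^{2}=(1+|p|^{2})(1-a\cdot x)$. Hence, for $|a|\leq1$, $F_{a}$ is a constant multiple of the squared $\mu$-distance function of [D] from a point $p$. We use $a$ in place of $p$ because the fibers of $\exp^{\mu}$ are flat in this coordinate.
\end{remark}

\begin{notation}
The parameters $\varepsilon\in\{0,1\}$ and $\beta\in(0,\frac{\pi}{2})$ determine
\[
\tau=\tan\beta,\qquad R=(1+\varepsilon)\beta,\qquad\alpha=(n-1)\,\tau\cot R,
\]
\[
f_{\varepsilon}(s)=n+s^{2}-\frac{n\varepsilon}{2}(1+s^{2}),\qquad m(q,t)=1-\varepsilon\,\frac{q-t}{2q}.
\]
Theorem 1 uses $\varepsilon=1$, and Theorem 2 uses $\varepsilon=0$. For $q=(1+s^{2})^{-1/2}$ one has
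\begin{equation}
f_{\varepsilon}(s)-\alpha=\left\{
\begin{array}{ll}
q^{-2} & \text{if }\varepsilon=0,\\[2pt]
\frac{1}{2}\left((n-1)\sec^{2}\beta-(n-2)q^{-2}\right) & \text{if }\varepsilon=1.
\end{array}\right. \label{excess}
\end{equation}
In particular, $f_{\varepsilon}(\tau)>\alpha$.
\end{notation}

\begin{definition}
Let $\Omega=\{x\in\Sigma:|\xi|<\tau\}=\{x\in\Sigma:q>\cos\beta\}$. The weight $\mu$ is called $(\varepsilon,\beta)$-admissible if
\[
\partial_{\nu}u=\tau\text{ on }\partial\Sigma,\quad\text{and}\quad\Delta u\leq f_{\varepsilon}(|\xi|)-\tau|H|\text{ on }\Omega.
\]
In this case $\Omega$ is open and disjoint from $\partial\Sigma$.
\end{definition}

On a great circle, with $n=1$ and $\varepsilon=1$, equality in the last condition reads $\mu^{\prime\prime}+\frac{1}{4}\mu=0$. This is the collapsing equation of [D].

\begin{definition}
A profile is a function $\psi$ on $(-\infty,1]$ which vanishes for $w\leq\cos^{2}\beta$ and equals $(w-\cos^{2}\beta)^{-1/2}\psi_{\ast}(w)$ for $w>\cos^{2}\beta$, where $\psi_{\ast}\geq0$ is smooth on $[\cos^{2}\beta,1]$. It is called positive if $\psi>0$ on $(\cos^{2}\beta,1)$. For $\cos\beta<q\leq1$ we define
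\[
T\psi(q)=q\int_{\R}\psi(q^{2}-t^{2})\,m(q,t)^{n}\,dt.
\]
\end{definition}

\section{Basic Properties of the Exponential Map}

For $x\in\Sigma-\partial\Sigma$ and $z=(t,y)\in\R\times N_{x}\cong\R^{3}$, put $\ell=q(q-t)$ and
\begin{align}
\Phi(x,z) & =(1-\ell)\,x+\ell\,\xi+y,\nonumber\\
M(x,z) & =g+\ell\,(\nabla^{2}u-du\otimes du-g)-\II\cdot y. \label{M}
\end{align}
The $C^{1}$ map $\Phi$ is the form that $\exp^{\mu}$ takes in the coordinate $a$, with each fiber parametrized isometrically. Both $\Phi$ and $M$ are affine in $z$.

\begin{proposition}\label{basic}
Let $x\in\Sigma-\partial\Sigma$.

i. $x$ is a critical point of $F_{a}$ if and only if $a=\Phi(x,z)$ for some $z$. The map $\Phi(x,\cdot)$ is an isometry onto an affine $3$-space, and $a=\Phi(x,z)$ satisfies
\begin{equation}
1-a\cdot x=\ell,\qquad1-|a|^{2}=q^{2}-|z|^{2}. \label{norm}
\end{equation}

ii. If $a=\Phi(x,z)$, then $\nabla^{2}F_{a}(x)=e^{u}M(x,z)$.

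iii. The absolute Jacobian of $\Phi$ with respect to $dx\,dz$ is $q\,|\det M|$.
\end{proposition}

\begin{proof}
i. We have $\nabla F_{a}=e^{u}((1-a\cdot x)\xi-a^{T})$. This vanishes exactly when $a=(1-\ell)x+\ell\xi+y$ with $\ell=1-a\cdot x$ and $y\in N_{x}$. The vector $\partial_{t}\Phi=q(x-\xi)$ has length one and is orthogonal to $N_{x}$. Finally,
\[
|a|^{2}=1-2\ell+\ell^{2}q^{-2}+|y|^{2}=1-q^{2}+t^{2}+|y|^{2}.
\]

ii. At the point $x$, the function $1-a\cdot x$ has differential $-\ell\,du$ and Hessian $(1-\ell)g-\II\cdot y$. The product rule gives the formula.

iii. Let $e_{1},\dots,e_{n}$ be an orthonormal basis of the tangent space at $x$, and $\xi_{i}=\xi\cdot e_{i}$. The vectors $E_{i}=e_{i}+\xi_{i}x$ span the orthogonal complement of the fiber directions $\R(x-\xi)\oplus N_{x}$, and their Gram determinant is $1+|\xi|^{2}=q^{-2}$. Differentiate $\Phi$ along $e_{j}$, keeping $t$ and the components of $y$ in an orthonormal normal frame fixed. Modulo the fiber directions,
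\[
\partial_{j}\Phi\equiv(1-\ell)e_{j}+\ell\Big(\sum_{i}u_{ij}e_{i}-\xi_{j}x\Big)-\sum_{i}(\II_{ij}\cdot y)\,e_{i}.
\]
Hence $\partial_{j}\Phi\cdot E_{i}=M_{ij}$. The derivatives in $z$ form an orthonormal basis of the fiber directions, so the absolute Jacobian is $|\det M|/\sqrt{q^{-2}}$.
\end{proof}

\begin{lemma}\label{slope}
If $|a|<\sin\beta$ and $|x|=1$, then $|a-(a\cdot x)x|<\tau\,(1-a\cdot x)$.
\end{lemma}

\begin{proof}
Let $b=a\cdot x$. Then $|a-bx|^{2}<\sin^{2}\beta-b^{2}$, and
\[
\tau^{2}(1-b)^{2}-(\sin^{2}\beta-b^{2})=(b-\sin^{2}\beta)^{2}\sec^{2}\beta\geq0.\qedhere
\]
\end{proof}

\begin{definition}
For $x\in\Omega$, let $\rho_{x}=(q^{2}-\cos^{2}\beta)^{1/2}$. By (\ref{norm}), $|z|<\rho_{x}$ is equivalent to $|\Phi(x,z)|<\sin\beta$. The cell of $x$ is
\[
C_{x}=\{z:|z|<\rho_{x}\text{ and }x\text{ minimizes }F_{\Phi(x,z)}\text{ on }\Sigma\}.
\]
We put $j_{x}=\det M(x,\cdot)$ on $C_{x}$, and $j_{x}=0$ elsewhere.
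\end{definition}

\begin{proposition}\label{cells}
Let $\mu$ be $(\varepsilon,\beta)$-admissible.

i. For $x\in\Omega$, $j_{x}\geq0$, and $\{j_{x}>\lambda\}$ is convex for every $\lambda>0$.

ii. For $x\in\Omega$ and $|z|<\rho_{x}$, $j_{x}(z)\leq m(q,t)^{n}$. Equality implies $M(x,z)=m(q,t)\,g$.

iii. There is a Borel set $\Omega^{\prime}\subset\Omega$ such that, for every bounded Borel function $\varphi$,
\begin{equation}
\int_{\{a\in\R^{n+3}:\,|a|<\sin\beta\}}\varphi(1-|a|^{2})\,da=\int_{\Omega^{\prime}}q\int_{\R^{3}}\varphi(q^{2}-|z|^{2})\,j_{x}(z)\,dz\,dx. \label{exact}
\end{equation}
\end{proposition}

\begin{proof}
i. Each of the conditions $F_{a}(x)\leq F_{a}(x^{\prime})$, $x^{\prime}\in\Sigma$, is affine in $a$. Hence $C_{x}$ is convex. On $C_{x}$ we have $M\geq0$ by Proposition \ref{basic}(ii). Since $M$ is affine in $z$, $(\det M)^{1/n}$ is concave on $C_{x}$.

ii. By Lemma \ref{slope}, $|y|\leq\tau\ell$. Therefore,
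\[
\operatorname{tr}M=n+\ell\,(\Delta u-|\xi|^{2}-n)-H\cdot y\leq n-\frac{n\varepsilon\ell}{2q^{2}}-\tau\ell|H|+|H||y|\leq n\,m(q,t).
\]
We have $m(q,t)>0$, since $|t|<q$. Both statements now follow from the inequality of the arithmetic and geometric means on $C_{x}$.

iii. The map $X(x)=e^{u(x)}x$ is locally injective. Its value determines $u(x)$ and the position vector $x$, and hence $F_{a}(x)$ for all $a$. Cover $\Sigma$ by finitely many compact sets $Q_{i}$ on which $X$ is injective, and let
\[
\Sigma^{\prime}=\bigcup\nolimits_{i}\left(Q_{i}-X^{-1}X(Q_{1}\cup\dots\cup Q_{i-1})\right).
\]
Then $\Sigma^{\prime}$ is Borel, and $X$ maps it bijectively onto $X(\Sigma)$. (If $\Sigma$ is embedded, then $\Sigma^{\prime}=\Sigma$.) Put $\Omega^{\prime}=\Omega\cap\Sigma^{\prime}$.

Let $|a|<\sin\beta$. The function $F_{a}$ has a minimizer $x\in\Sigma^{\prime}$. Along $\partial\Sigma$, Lemma \ref{slope} gives
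\[
\partial_{\nu}F_{a}=e^{u}\left(\tau(1-a\cdot x)-a\cdot\nu\right)>0,
\]
so $x$ is an interior point. By Proposition \ref{basic}(i), $a=\Phi(x,z)$ for a unique $z$, and (\ref{norm}) shows that $x\in\Omega^{\prime}$ and $z\in C_{x}$.

The function $G$ is concave, and hence differentiable almost everywhere. At a point $a$ of differentiability, every minimizer $x$ satisfies $X(x)=-\nabla G(a)$, so only one of them lies in $\Sigma^{\prime}$. Thus almost every $a$ with $|a|<\sin\beta$ has exactly one preimage under $\Phi$ in the Borel set $\{(x,z):x\in\Omega^{\prime},\ z\in C_{x}\}$. The area formula and Proposition \ref{basic}(iii) give (\ref{exact}).
\end{proof}

\section{Convex Cells and the Volume Inequality}

Since (\ref{exact}) is an identity, it can be applied to a function $\varphi$ which changes sign. The upper bound for $j_{x}$ is then not sufficient by itself, and we combine it with the convexity in Proposition \ref{cells}(i).

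\begin{notation}
In the next two lemmas, $D=\{z=(t,y)\in\R\times\R^{2}:|z|<\rho\}$, and $\phi\geq0$ is a $C^{1}$ function on $[0,\infty)$ which vanishes on $[\rho^{2},\infty)$. We consider the signed measure
\[
d\sigma=-\tfrac{1}{\pi}\,\phi^{\prime}(|z|^{2})\,dz.
\]
Integration over the planes orthogonal to a unit vector $v$ gives
\begin{equation}
\sigma(\{z\cdot v\geq d\})=\int_{d}^{\infty}\phi(t^{2})\,dt. \label{half}
\end{equation}
\end{notation}

\begin{lemma}\label{shadow}
Let $p\in\R^{3}$, and let $U$ be a Borel set disjoint from $\{|z|<|p|\}$. Assume that $p+s(z-p)\in U$ whenever $z\in U$ and $s\geq1$. Then $\sigma(U)\geq0$. If $\sigma(U)=0$ and $\phi>0$ on $(0,\rho^{2})$, then $U\cap D$ has volume zero.
\end{lemma}

\begin{proof}
Let $\Lambda(r)=r^{-1}\operatorname{Area}(U\cap\{|z|=r\})$. Then $0\leq\Lambda(r)\leq4\pi r$, and $\Lambda(r)=0$ for $r<|p|$. For $r>|p|$ and a unit vector $v$, put
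\[
b=p\cdot v,\qquad l=\sqrt{r^{2}-|p|^{2}+b^{2}}>|b|.
\]
The ray from $p$ in the direction $v$ meets the sphere $|z|=r$ once, at distance $l-b$ from $p$. The cosine of its angle with the normal there is $l/r$. Hence,
\[
\Lambda(r)=\int_{\Sp^{2}}\frac{(l-b)^{2}}{l}\,\mathbf{1}_{U}\big(p+(l-b)v\big)\,dv.
\]
The first factor has $l$-derivative $1-b^{2}/l^{2}>0$, and the second is nondecreasing in $l$ by assumption. So $\Lambda$ is nondecreasing, if we disregard its value at $r=|p|$. Integration by parts gives
\[
\sigma(U)=-\frac{1}{\pi}\int_{0}^{\rho}\phi^{\prime}(r^{2})\,r\,\Lambda(r)\,dr=\frac{1}{2\pi}\int_{(0,\rho)}\phi(r^{2})\,d\Lambda(r)\geq0.
\]
Under the last hypotheses $\Lambda$ is constant on $(0,\rho)$, and the constant is $\Lambda(0+)=0$.
\end{proof}

\begin{lemma}\label{convex}
Let $j:D\rightarrow\lbrack0,\infty)$ be such that $\{j>\lambda\}$ is convex for all $\lambda>0$. Assume that $j(t,y)\leq k(t)$, where $k$ is continuous and nondecreasing on $[-\rho,\rho]$. Then,
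\[
\int_{D}j\,d\sigma\leq\int_{-\rho}^{\rho}\phi(t^{2})\,k(t)\,dt.
\]
If equality holds and $\phi>0$ on $(0,\rho^{2})$, then $j=k$ almost everywhere in $D$.
\end{lemma}

\begin{proof}
The right side equals $\int_{D}k\,d\sigma$. Fix $\lambda>0$. Let $K$ be the closure of $\{j>\lambda\}$, which differs from that convex set by a null set. Write $\{z\in D:k(t)>\lambda\}$ as $K^{\ast}=D\cap\{t>t_{0}\}$ with $|t_{0}|\leq\rho$. Then $K$ lies in the closure of $K^{\ast}$. By integration over $\lambda$, it suffices to prove the following.

\textbf{Claim.} $\sigma(K)\leq\sigma(K^{\ast})$. If equality holds and $\phi>0$ on $(0,\rho^{2})$, then $K$ and $K^{\ast}$ have the same volume.

For $K=\varnothing$ this follows from (\ref{half}). Otherwise, let $p$ be a point of $\partial K$ closest to the origin.

\textbf{Case 1.} $0\notin K$. Put $d=|p|$ and $W=\{z\cdot p/|p|\geq d\}$. The half-space $W$ supports $K$ at $p$, and it is disjoint from $\{|z|<|p|\}$. Since $p\in K$, we have $t_{0}\leq d$.

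\textbf{Case 2.} $0\in K$. Put $d=-|p|$, and let $W$ be any closed half-space which supports $K$ at $p$. Now $K$ contains $\{|z|\leq|p|\}$, so $W=\{z\cdot v\geq d\}$ for a unit vector $v$. Since $(d,0)\in K$, we have $t_{0}\leq d$.

In both cases $U=W-K$ is disjoint from $\{|z|<|p|\}$. A ray from $p$ through a point of $U$ stays in $W$, and it does not return to $K$, by convexity. Hence Lemma \ref{shadow} applies to $U$, and by (\ref{half}),
\[
\sigma(K)\leq\sigma(W)=\int_{d}^{\infty}\phi(t^{2})\,dt\leq\int_{t_{0}}^{\infty}\phi(t^{2})\,dt=\sigma(K^{\ast}).
\]
If $\phi>0$ on $(0,\rho^{2})$ and equality holds, then $U\cap D$ is a null set and $d=t_{0}$. So $K$ has the volume of $W\cap D$, which is that of $K^{\ast}$.
\end{proof}

\begin{proposition}\label{volume}
Let $\mu$ be $(\varepsilon,\beta)$-admissible, and let $\psi$ be a profile.

i. One has
\begin{equation}
\int_{\R^{n+1}}\psi(1-|a|^{2})\,da\leq\int_{\Omega}T\psi(q)\,dx. \label{vol}
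\end{equation}

ii. If $\psi$ is positive and equality holds, then on $\Omega$,
\begin{equation}
\II=0,\qquad\nabla^{2}u-du\otimes du=\left(1-\tfrac{\varepsilon}{2}(1+|\xi|^{2})\right)g. \label{rigid}
\end{equation}
\end{proposition}

\begin{proof}
i. First, let $\psi\geq0$ be any $C^{1}$ function which vanishes for $w\leq\cos^{2}\beta$. Apply (\ref{exact}) to $\varphi=\psi^{\prime}/\pi$. After integration over two of the $n+3$ variables, the left side of (\ref{exact}) becomes the left side of (\ref{vol}). For $x\in\Omega^{\prime}$, Proposition \ref{cells} allows us to use Lemma \ref{convex} with
\[
\rho=\rho_{x},\qquad\phi(s)=\psi(q^{2}-s),\qquad j=j_{x},\qquad k(t)=m(q,t)^{n}.
\]
Hence the right side of (\ref{exact}) is at most $\int_{\Omega^{\prime}}T\psi(q)\,dx\leq\int_{\Omega}T\psi(q)\,dx$. A profile is an increasing limit of such functions, obtained by cutting it off near $\cos^{2}\beta$. So (\ref{vol}) follows by monotone convergence.

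ii. Both $\psi_{1}=(w-\cos^{2}\beta)^{2}\psi$ and $\psi-\psi_{1}$ are profiles, and both sides of (\ref{vol}) are finite and linear in $\psi$. Hence equality holds for $\psi_{1}$, which is $C^{1}$ and positive. By the proof of (i), $\Omega-\Omega^{\prime}$ is a null set, and Lemma \ref{convex} is an equality for almost every $x\in\Omega$. For such $x$, Proposition \ref{cells}(ii) gives
\[
M(x,z)=m(q,t)\,g=\left(1-\tfrac{\varepsilon}{2}\,\ell\,q^{-2}\right)g
\]
for almost all $z$ with $|z|<\rho_{x}$. Comparing the coefficients of $y$ and $\ell$ with (\ref{M}), we obtain (\ref{rigid}) at $x$. By continuity it holds on all of $\Omega$.
\end{proof}

\section{Examples}

In the first two examples $o\in\Sp^{n}\subset\R^{n+1}$ is the center of $B_{R}$, and $r$ is the spherical distance from $o$.

\begin{example}
Let $\varepsilon=1$ and $\mu=\cos\frac{r}{2}$ on $\Sp^{n}-\{-o\}$. Then $|\xi|=\tan\frac{r}{2}$, $q=\cos\frac{r}{2}$, and
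\[
\Delta u=\tfrac{1}{2}(1+|\xi|^{2})+\tfrac{n-1}{2}(1-|\xi|^{2})=f_{1}(|\xi|).
\]
For $|t|<q$, the point $a=\Phi(x,t,0)=-o+m(q,t)(x+o)$ runs through the chord from $-o$ to $x$. All the chords end at $-o$, as in [D, Example 1], and they cover the open unit ball of $\R^{n+1}$ exactly once. Since $(x+o)\cdot x=2q^{2}$, one has
\[
da=2q^{2}m^{n}\,dm\,dx=q\,m^{n}\,dt\,dx,\qquad1-|a|^{2}=q^{2}-t^{2}.
\]
\end{example}

\begin{example}
Let $\varepsilon=0$ and $\mu=\sqrt{\cos r}$ on the open hemisphere. Then $|\xi|=\tan r$, $q=\cos r$, and $\Delta u=n+|\xi|^{2}=f_{0}(|\xi|)$. The chords $a=\Phi(x,t,0)=x-(q-t)o$, $|t|<q$, are parallel, and again they cover the open unit ball exactly once. One has $da=q\,dt\,dx$ and $1-|a|^{2}=q^{2}-t^{2}$.
\end{example}

In both examples $\{q>\cos\beta\}$ is the interior of $B_{R}$. Therefore, for every profile,
\begin{equation}
\int_{\R^{n+1}}\psi(1-|a|^{2})\,da=\int_{B_{R}}T\psi\Big(\cos\frac{r}{1+\varepsilon}\Big)\,dx. \label{model}
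\end{equation}
The divergence theorem on $B_{R}$ gives
\begin{equation}
\int_{B_{R}}f_{\varepsilon}\Big(\tan\frac{r}{1+\varepsilon}\Big)\,dx=\tau\,V^{\prime}(R). \label{flux}
\end{equation}

It remains to find profiles for which $T\psi$ is a multiple of (\ref{excess}). This is an Abel equation with a Chebyshev kernel, of the type considered in [Co]. For $\cos^{2}\beta<w\leq1$, define $\theta\in(0,\beta]$ by $\cos\theta=w^{-1/2}\cos\beta$, and consider
\begin{equation}
\psi(w)=w^{-1-\varepsilon n/2}\,\frac{b(\theta)}{\sin\theta}. \label{profile}
\end{equation}
This is a profile whenever $b$ is a polynomial in $\cos\theta$ which is nonnegative on $[0,\beta]$. To compute $T\psi(q)$, let $c=q\sec\beta>1$ and substitute
\[
t=q\tanh\eta,\qquad\sinh\eta=\sqrt{c^{2}-1}\,\sin\zeta,\qquad|\zeta|<\tfrac{\pi}{2}.
\]
With $\chi=\cosh\eta$ and $w=q^{2}-t^{2}=q^{2}\chi^{-2}$, we have
\[
\cos\theta=\frac{\chi}{c},\qquad\frac{q\,dt}{w}=d\eta,\qquad\frac{d\eta}{\sin\theta}=\frac{d\zeta}{\cos\theta},\qquad w^{-\varepsilon n/2}m^{n}=\Big(\frac{e^{\eta}}{2q}\Big)^{\varepsilon n}.
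\]
Since $\theta$ is even in $\eta$, it follows that
\begin{equation}
T\psi(q)=\pi\,(2q)^{-\varepsilon n}\Big\langle\frac{b(\theta)}{\cos\theta}\cosh(\varepsilon n\eta)\Big\rangle, \label{mean}
\end{equation}
where $\langle\cdot\rangle$ is the mean over $\zeta$. From $\chi^{2}=\cos^{2}\zeta+c^{2}\sin^{2}\zeta$ one obtains
\[
\langle\chi^{2}\rangle=\tfrac{1}{2}(1+c^{2}),\qquad\langle\chi^{4}\rangle=\tfrac{1}{8}(3+2c^{2}+3c^{4}).
\]

\begin{example}
Let $\varepsilon=1$, $n\in\{2,3,4\}$ and $b(\theta)=\cos((n-3)\theta)$. Then $\psi$ is a positive profile for every $\beta<\frac{\pi}{2}$. The mean in (\ref{mean}) is
\begin{align*}
\langle2\chi^{2}-1\rangle & =c^{2} & & \text{for }n=2,\\
c\,\langle4\chi^{2}-3\rangle & =2c^{3}-c & & \text{for }n=3,\\
\langle8\chi^{4}-8\chi^{2}+1\rangle & =3c^{4}-2c^{2} & & \text{for }n=4.
\end{align*}
In each case it equals $(n-1)c^{n}-(n-2)c^{n-2}$. Hence,
\[
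T\psi(q)=\pi\,2^{-n}\sec^{n-2}\beta\,\left((n-1)\sec^{2}\beta-(n-2)q^{-2}\right),
\]
which is a positive constant multiple of (\ref{excess}).
\end{example}

\begin{example}
Let $\varepsilon=0$, and let $n\geq2$ be arbitrary.

A. For $b(\theta)=\cos\theta$, $\psi$ is a profile for every $\beta<\frac{\pi}{2}$, and $T\psi=\pi$.

B. For $b(\theta)=\cos\theta\cos2\theta$, $\psi$ is a positive profile when $\beta\leq\frac{\pi}{4}$, and
\[
T\psi(q)=\pi\,\langle2\chi^{2}c^{-2}-1\rangle=\pi\,q^{-2}\cos^{2}\beta.
\]
This is again a positive constant multiple of (\ref{excess}).
\end{example}

\begin{remark}
The function $\cos((n-3)\theta)$ of Example 3 changes sign on $(0,\frac{\pi}{2})$ when $n\geq5$, and the function in Example 4B changes sign at $\frac{\pi}{4}$. These are the reasons for the hypotheses on $n$ and $|\Sigma|$ in Theorems 1 and 2. The restriction on the codimension comes from Lemma \ref{convex}, which compares a fiber of dimension three with a chord.
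\end{remark}

\section{The Choice of the Weight}

We have $I^{\prime}(V(R))=(n-1)\cot R$, so $I$ is strictly concave. The next proposition bounds the left side of (\ref{main}) from below by a tangent line of $I$.

\begin{proposition}\label{tangent}
Let $\Sigma$ be connected. Assume either that $\varepsilon=1$ and $2\leq n\leq4$, or that $\varepsilon=0$ and $\beta\leq\frac{\pi}{4}$. Let $h\geq|H|$ be continuous, and let $u\in C^{2}(\Sigma)$ satisfy
\[
\Delta u=f-\tau h\text{ on }\Sigma,\qquad\partial_{\nu}u=\tau\text{ on }\partial\Sigma,
\]
where $f=f_{\varepsilon}(|\xi|)$ on $\Omega$ and $f\geq f_{\varepsilon}(\tau)$ on $\Sigma-\Omega$.

i. One has
\begin{equation}
|\partial\Sigma|+\int_{\Sigma}h\geq V^{\prime}(R)+(n-1)\cot R\,\big(|\Sigma|-V(R)\big). \label{line}
\end{equation}

ii. If equality holds, then $\Sigma$ is a geodesic ball of radius $R$ in a great $n$-sphere.
\end{proposition}

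\begin{proof}
i. The weight $e^{-u/2}$ is $(\varepsilon,\beta)$-admissible. Apply Proposition \ref{volume} to the profile of Example 3 or 4B. By (\ref{model}) and (\ref{flux}),
\[
\int_{\Omega}(f-\alpha)\geq\int_{B_{R}}\Big(f_{\varepsilon}\Big(\tan\frac{r}{1+\varepsilon}\Big)-\alpha\Big)=\tau V^{\prime}(R)-\alpha V(R).
\]
On $\Sigma-\Omega$ we have $f\geq f_{\varepsilon}(\tau)>\alpha$. Hence, by the divergence theorem,
\[
\tau\Big(|\partial\Sigma|+\int_{\Sigma}h\Big)=\int_{\Sigma}f\geq\alpha|\Sigma|+\int_{\Omega}(f-\alpha)\geq\tau V^{\prime}(R)+\alpha\big(|\Sigma|-V(R)\big).
\]
Division by $\tau$ gives (\ref{line}).

ii. If equality holds, then $\Sigma-\Omega$ is a null set and (\ref{vol}) is an equality. So $\Omega$ is dense, and both $|\xi|\leq\tau$ and (\ref{rigid}) hold on all of $\Sigma$. In particular, the immersion is a local isometry into a great sphere $\Sp^{n}$.

Let $v=e^{-u}$ and $b=\frac{\varepsilon}{2}v(1+|\xi|^{2})$. By (\ref{rigid}), $\nabla^{2}v=(b-v)g$. Differentiating $2vb=\varepsilon(v^{2}+|\nabla v|^{2})$, we find $v\,db=(\varepsilon-1)b\,dv=0$. So $b$ is constant, and then the vector $Z=\nabla v+(v-b)x$ has derivative zero. Thus $v=b+Z\cdot x$, where $|Z|=b$ if $\varepsilon=1$, and $b=0$ if $\varepsilon=0$. This means that $\mu$ is a constant multiple of the weight of Example 1 or 2 with $o=Z/|Z|$, and $|\xi|=\tan\frac{r}{1+\varepsilon}$.

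Since $|\xi|\leq\tau$ on $\Sigma$, with equality on $\partial\Sigma$, the immersion maps $\Sigma$ into $B_{R}$ and $\partial\Sigma$ into $\partial B_{R}$. A local isometry of a compact manifold with this property is a covering map. As $B_{R}$ is simply connected, it is an isometry.
\end{proof}

\begin{lemma}\label{neumann}
Let $\Sigma$ be connected, and let $h\geq0$ be Lipschitz with $P=|\partial\Sigma|+\int_{\Sigma}h>0$. Then there exist $\tau>0$ and $u\in C^{2}(\Sigma)$ such that
\[
\Delta u=f_{1}\big(\min(|\nabla u|,\tau)\big)-\tau h\text{ on }\Sigma,\qquad\partial_{\nu}u=\tau\text{ on }\partial\Sigma.
\]
\end{lemma}

\begin{proof}
Recall that $f_{1}(s)=\frac{n}{2}-\frac{n-2}{2}s^{2}$. (For $n=2$ the problem is linear, and $\tau=|\Sigma|/P$.) Given $v\in C^{1}(\Sigma)$, the function
\[
\tau\longmapsto\tau P-\int_{\Sigma}f_{1}\big(\min(|\nabla v|,\tau)\big)
\]
is continuous, and it increases at rate at least $P$. It is negative at $0$ and nonnegative at $\tau_{1}=n|\Sigma|/(2P)$. Hence it has a unique zero $\tau(v)\in(0,\tau_{1}]$, which depends continuously on $v$.

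The choice of $\tau(v)$ is the compatibility condition of the linear Neumann problem
\[
\Delta u=f_{1}\big(\min(|\nabla v|,\tau(v))\big)-\tau(v)h,\qquad\partial_{\nu}u=\tau(v).
\]
Let $S(v)$ be its solution with mean zero. The data are bounded independently of $v$. By the $L^{p}$ estimates [ADN] with $p>n$, $S$ maps $C^{1}(\Sigma)$ continuously into a bounded subset of $W^{2,p}(\Sigma)$, which is precompact in $C^{1}(\Sigma)$. Schauder's theorem gives a fixed point $u$. For this $u$ the right side of the equation is H\"{o}lder continuous, so $u\in C^{2}(\Sigma)$ by the Schauder theory of the Neumann problem [GT, Section 6.7].
\end{proof}

\begin{lemma}\label{robin}
Let $\Sigma$ be connected, and for $\tau\geq0$ let
\[
\lambda(\tau)=\inf\Big\{\int_{\Sigma}\big(|\nabla v|^{2}+\tau|H|v^{2}\big)+\tau\int_{\partial\Sigma}v^{2}\ :\ \int_{\Sigma}v^{2}=1\Big\}.
\]

i. There is $u\in C^{2}(\Sigma)$ with $\Delta u=\lambda(\tau)+|\nabla u|^{2}-\tau|H|$ and $\partial_{\nu}u=\tau$.

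ii. If $\tau>0$ and $\lambda(\tau)\leq n$, then $|\Sigma|\geq V(\arctan\tau)$.
\end{lemma}

\begin{proof}
i. The number $\lambda(\tau)$ is the first eigenvalue of $-\Delta+\tau|H|$ with the boundary condition $\partial_{\nu}v=-\tau v$. Since $|H|$ is Lipschitz, a first eigenfunction $v\geq0$ lies in $C^{2}(\Sigma)$. It is positive on all of $\Sigma$ by the strong maximum principle and Hopf's lemma. Take $u=-\log v$.

ii. Let $\beta=\arctan\tau$. The weight $e^{-u/2}$ is $(0,\beta)$-admissible. Proposition \ref{volume}, Example 4A and (\ref{model}) give $|\Omega|\geq V(\beta)$.
\end{proof}

\subsection{Proofs of the Theorems}

Geodesic balls of great spheres give equality in (\ref{main}) by the definition of $I$. Since $I$ is strictly concave and $I(0)=0$, it is strictly subadditive. So if (\ref{main}) holds for each component of a disconnected $\Sigma$, then it holds strictly for $\Sigma$. Hence we may assume that $\Sigma$ is connected.

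\begin{proof}
\textbf{Theorem 1}

Let $\delta>0$ and $h=|H|+\delta$. Take $\tau$ and $u$ from Lemma \ref{neumann}, and put $\varepsilon=1$ and $\beta=\arctan\tau$. Then Proposition \ref{tangent} applies. The right side of (\ref{line}) is at least $I(|\Sigma|)$ by concavity, whatever the value of $R\in(0,\pi)$ is. Letting $\delta\rightarrow0$, we obtain (\ref{main}).

If equality holds in (\ref{main}), then its left side is positive, and Lemma \ref{neumann} can be used with $h=|H|$. For this choice (\ref{line}) is an equality, and Proposition \ref{tangent}(ii) completes the proof.
\end{proof}

\begin{proof}
\textbf{Theorem 2}

The function $\lambda$ of Lemma \ref{robin} is concave and nonnegative. A constant test function shows that $\lambda(\tau)$ is at most a constant multiple of $\tau$. So $\lambda$ is continuous on $[0,\infty)$, and $\lambda(0)=0$. If $\lambda(1)<n$, then $\lambda(\tau)\leq n$ for some $\tau>1$, and Lemma \ref{robin}(ii) gives $|\Sigma|>V(\pi/4)$, contrary to the hypothesis.

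Hence $\lambda(\tau)=n$ for some $\tau\in(0,1]$. The function $u$ of Lemma \ref{robin}(i) satisfies the hypotheses of Proposition \ref{tangent} with $\varepsilon=0$, $\beta=\arctan\tau\leq\frac{\pi}{4}$, $h=|H|$ and $f=n+|\xi|^{2}$. The inequality and its case of equality follow from the concavity of $I$, as before.
\end{proof}

\begin{proof}
\textbf{Theorem 3}

i. By Theorems 1 and 2, every smooth compact subdomain $\Sigma_{0}\subset\Sigma$ satisfies $|\partial\Sigma_{0}|\geq I(|\Sigma_{0}|)$. Under this hypothesis the Faber--Krahn symmetrization [Cha, Section IV.2] gives $\lambda_{1}(\Sigma)\geq\lambda_{1}(B_{R})$.

ii. A Dirichlet eigenfunction is a test function for $\lambda(\tau)$. Hence $\lambda(\tau)\leq\lambda_{1}(\Sigma)\leq n$ for all $\tau$. Let $\tau\rightarrow\infty$ in Lemma \ref{robin}(ii).
\end{proof}

\section{References}

[ADN]\qquad S. Agmon, A. Douglis and L. Nirenberg, \textit{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions, I}, Comm. Pure Appl. Math. \textbf{12} (1959) 623--727.

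[Bo]\qquad G. Bol, \textit{Isoperimetrische Ungleichungen f\"{u}r Bereiche auf Fl\"{a}chen}, Jahresber. Deutsch. Math.-Verein. \textbf{51} (1941) 219--257.

[Br]\qquad S. Brendle, \textit{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021) 595--603.

[Cab]\qquad X. Cabr\'{e}, \textit{Elliptic PDE's in probability and geometry: symmetry and regularity of solutions}, Discrete Contin. Dyn. Syst. \textbf{20} (2008) 425--457.

[Car]\qquad T. Carleman, \textit{Zur Theorie der Minimalfl\"{a}chen}, Math. Z. \textbf{9} (1921) 154--160.

[CM]\qquad J. S. Case and D. Mengesha, \textit{The sharp $L^{2}$-Michael--Simon inequality}, preprint, arXiv:2610.12309.

[Cha]\qquad I. Chavel, \textit{Eigenvalues in Riemannian Geometry}, Academic Press, Orlando, 1984.

[Cho]\qquad J. Choe, \textit{Isoperimetric inequalities of minimal submanifolds}, in Global Theory of Minimal Surfaces, Clay Math. Proc. \textbf{2}, Amer. Math. Soc., 2005, 325--369.

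[CG1]\qquad J. Choe and R. Gulliver, \textit{The sharp isoperimetric inequality for minimal surfaces with radially connected boundary in hyperbolic space}, Invent. Math. \textbf{109} (1992) 495--503.

[CG2]\qquad J. Choe and R. Gulliver, \textit{Isoperimetric inequalities on minimal submanifolds of space forms}, Manuscripta Math. \textbf{77} (1992) 169--189.

[Co]\qquad A. M. Cormack, \textit{Representation of a function by its line integrals, with some radiological applications}, J. Appl. Phys. \textbf{34} (1963) 2722--2727.

[D]\qquad O. C. Durumeric, \textit{Nonuniform thickness and weighted distance}, arXiv:0705.2407.

[GT]\qquad D. Gilbarg and N. S. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, second edition, Springer, Berlin, 1983.

[GH]\qquad C. E. Guti\'{e}rrez and Q. Huang, \textit{The refractor problem in reshaping light beams}, Arch. Ration. Mech. Anal. \textbf{193} (2009) 423--443.

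[HX]\qquad B.-X. Han and Z.-F. Xu, \textit{Optimal transport and the ABP method in higher codimension}, preprint, arXiv:2608.27248.

[LSY]\qquad P. Li, R. Schoen and S.-T. Yau, \textit{On the isoperimetric inequality for minimal surfaces}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{11} (1984) 237--244.

[P]\qquad D. Pham, \textit{Some geometric inequalities by the ABP method}, arXiv:2305.05819.

\end{document}
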